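\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{exa}{Example}
\newtheorem{quest}{Question}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BH}{\mathbb H}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CB}{\mathcal B}\newcommand{\CL}{\mathcal L}\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}\newcommand{\CR}{\mathcal R}\newcommand{\CU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\ff}{\mathfrak f}\newcommand{\fp}{\mathfrak p}
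\newcommand{\bs}{\backslash}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{When periodic maximal flats do not bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the irreducible higher rank symmetric spaces in whose finite volume quotients a periodic maximal flat can be non-zero in rational homology. Outside the types $A_n$ and $D_4$ we decide, for every quotient and every periodic maximal flat, whether this happens in a finite cover. The proof rests on a non-vanishing theorem for central values of Hecke $L$-functions.
\end{abstract}
\maketitle

\section{Introduction}
Let $M=\Gamma\bs S$ be a {\em locally symmetric manifold}, by which we mean a finite volume quotient of a symmetric space $S$ of non-compact type, and let $r$ be the rank of $S$. A {\em periodic maximal flat} is a totally geodesic immersion $\phi:F\to M$ of a closed flat manifold of dimension $r$. Replacing $F$ by a finite cover, we always take it to be an oriented torus. The flat is {\em essential} if $\phi_*[F]\neq0$ in $H_r(M;\BQ)$, and otherwise it {\em bounds}. It is {\em virtually essential} if some finite cover of $F$ lifts to an essential flat in a finite cover of $M$.

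Pettet and Souto \cite{PS} proved that no periodic maximal flat can be homotoped out of every compact set. The questions they left about homotopies of flats were answered by Solan and Tamam \cite{SolanTamam}. Avramidi and Nguyen Phan \cite{ANP} suggested that the theorem of Pettet and Souto should have a homological counterpart, and showed that the periodic maximal flats associated to $\SL_n\BZ$ are virtually essential. Our main result says for which symmetric spaces there is such a counterpart. Lie groups are named up to local isomorphism.

\begin{thm}\label{main}
Let $S$ be an irreducible symmetric space of rank at least $2$, with isometry group $G$.
\begin{enumerate}
\item If $G$ is $\Sp_{2n}\BR$, or $\SO(p,q)$ with $p+q\ne8$, then in every finite volume quotient of $S$ every periodic maximal flat is virtually essential.
\item If $G$ is $\SL_n\BR$, $\SL_n\BC$, $\SU(p,q)$, or $\SO(p,q)$ with $p+q=8$, then $S$ has both compact and non-compact finite volume quotients in which every periodic maximal flat is virtually essential.
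\item For all other $G$, every periodic maximal flat in every finite volume quotient of $S$ bounds.
\end{enumerate}
\end{thm}

\begin{exa}
If $\Gamma$ is a torsion free subgroup of finite index in $\Sp_{2g}\BZ$, then every periodic maximal flat in the Siegel modular variety $\Gamma\bs S$ is virtually essential. If instead $\Gamma$ has finite index in $G_2(\BZ)$, then the periodic maximal flats are $2$-tori which are not peripheral, and yet bound in every finite cover.
\end{exa}

Part (3) follows from known vanishing theorems. The substance of Theorem \ref{main} lies in (1) and (2), which are consequences of a statement that also covers products and spaces of rank one.

\begin{thm}\label{list}
Let $M$ be an irreducible arithmetic locally symmetric manifold. Every periodic maximal flat in $M$ is virtually essential in each of the following cases.
\begin{itemize}
\item[(a)] Every irreducible factor of $S$ is the symmetric space of a group $\Sp_{2n}\BR$, or of a group $\SO(p,q)$ with $p+q\neq4,8$.
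\item[(b)] $M$ is defined by a quadratic form over a totally real field.
\item[(c)] $M$ is defined by a hermitian form over a quadratic extension $k(\sqrt{-d})/k$, where $d$ is a totally positive element of a totally real subfield of $k$.
\item[(d)] $M$ is defined by a hermitian form over a quadratic extension $k'/k$, where $k$ is totally real and the form is definite at every real place which does not split in $k'$.
\end{itemize}
\end{thm}

The covers we produce are cut out by congruence conditions. Case (a) includes all Hilbert modular varieties. Case (c) includes the cocompact lattices of simplest type in $\SU(n,1)$, where it says that every element of infinite order has a power which survives in the rational abelianization of a congruence subgroup. In section \ref{sec:remarks} we add $\SL_n$ over imaginary quadratic fields to the list, and say which lattices remain untreated.

Besides \cite{ANP}, essential flats have been constructed by Tshishiku \cite{Tshishiku} for orthogonal groups and by Zschumme \cite{Zschumme} for products of hyperbolic planes, and they have been counted by Studenmund and Tshishiku \cite{ST}. These arguments follow Millson and Raghunathan \cite{MR}: one intersects the flat with a totally geodesic submanifold of codimension $r$. By a theorem of Berndt and Olmos \cite{BO}, the only irreducible symmetric spaces which contain such a submanifold are those of $\SL_n\BR$ and $\SO(p,q)$. So the method is unavailable for $\Sp_{2n}\BR$ with $n\ge3$, for $\SU(p,q)$, and for $\SL_n\BC$.

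We integrate differential forms instead. The integrals are governed by central values of $L$-functions, and the main step is the following theorem.

\begin{thm}\label{nonvanishing}
Let $E/E_0$ be a quadratic extension of number fields with quadratic character $\eta$. Let $\lambda$ be a unitary Hecke character of $E$ with root number $+1$ whose restriction to the ideles of $E_0$ is $\eta$. Then
$$L(\tfrac12,\lambda\chi)\neq0$$
for infinitely many finite order Hecke characters $\chi$ of $E$ which are trivial on the ideles of $E_0$, at all archimedean places, and at all places which do not split in $E/E_0$.
\end{thm}

For CM extensions, results of this kind go back to Rohrlich \cite{Rohrlich84}. The extensions coming from flats of positive dimension are in general not CM. They have infinitely many units of relative norm one, since these units are what makes the flat periodic. The character $\chi$ has to kill them, and this can leave almost no characters of a given conductor. Rohrlich overcame the analogous difficulty for ray class characters in \cite{Rohrlich89} by choosing moduli modulo which the units have small image, and we borrow this idea.

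Here is an outline of the proof of Theorem \ref{list}. Each manifold in the list, multiplied if necessary by a torus, maps to a locally symmetric manifold of the same rank defined by a hermitian form over a CM field. On the covers of the latter there are holomorphic $r$-forms given by theta functions, constructed by Borel and Wallach \cite{BW} and Anderson \cite{Anderson}. A periodic maximal flat determines a product of norm one tori of extensions $E/E_0$, and the Fourier coefficients of the theta functions along these tori are controlled by the numbers $L(\frac12,\lambda\chi)$. The characters $\chi$ of finite order are precisely those which are constant along the lifts of the flat. Thus Theorem \ref{nonvanishing} yields a lift with non-zero period. To prove Theorem \ref{nonvanishing} we average over characters whose conductor is a product of primes $\ell$ for which all the numbers $\ell-1$ divide one small integer. Ideals of small norm could still cancel the main term. We show that a few primes meet all of these ideals, and remove them by making $\chi$ ramify at those primes.

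In section \ref{sec:background} we collect facts on flats and theta functions. Part (3) of Theorem \ref{main} is proved in section \ref{sec:bound} and Theorem \ref{nonvanishing} in section \ref{sec:central}. We treat unitary groups in section \ref{sec:unitary} and deduce Theorems \ref{list} and \ref{main} in section \ref{sec:proof}. Section \ref{sec:remarks} contains some remarks and a question.

\section{Flats and theta functions}\label{sec:background}

\subsection{Flats}
A maximal flat $\tilde F\subset S$ is an orbit of the identity component $A$ of a unique maximal $\BR$-split torus, and the centralizer of $A$ is the product of $A$ and a compact group. If $\tilde F$ covers a periodic flat, then $\Gamma$ contains a subgroup $\Lambda\simeq\BZ^r$ of this centralizer which projects isomorphically to a lattice in $A$. The elements of $\Lambda$ are semisimple, and a real algebraic group containing one of them also contains its projection to $A$. See \cite[Section 3]{PS}.

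Say that a subgroup $\Lambda\simeq\BZ^r$ of a group $\Gamma$ is {\em virtually essential} if
$$H_r(\Lambda\cap\Gamma';\BQ)\to H_r(\Gamma';\BQ)$$
is non-zero for some $\Gamma'\subset\Gamma$ of finite index. The same then holds for every finite index subgroup of $\Gamma'$. Hence the notion is unchanged when $\Lambda$ and $\Gamma$ are replaced by finite index subgroups, and for flats it agrees with the earlier one. Naturality and the K\"unneth formula give:

\begin{lem}\label{transfer}
Let $Z$ be free abelian of finite rank and let $f:\Gamma\times Z\to\Gamma_1$ be a homomorphism which is injective on $\Lambda\times Z$. If $f(\Lambda\times Z)$ is virtually essential in $\Gamma_1$, then $\Lambda$ is virtually essential in $\Gamma$.\qed
\end{lem}

\subsection{The Weil representation}\label{sec:weil}
Let $V$ be a non-degenerate hermitian space over a quadratic extension $k'/k$ of number fields, and let $\BA$ denote the adeles of $k$. Multiplying the form by a non-zero element of trace zero and taking traces turns $V$ into a symplectic space over $k$. After choosing an additive character we get the Weil representation of its adelic metaplectic group, and a theta functional $\theta$ invariant under the rational symplectic group. The metaplectic cover splits over $\UU(V)(\BA)$ compatibly with the rational points \cite{GR}. Any such splitting gives a representation $\omega=\omega_\infty\otimes\omega_f$ of $\UU(V)(\BA)$, which we call a {\em Weil representation}. We are free to twist it by an automorphic character of the determinant. The underlying space and the functional $\theta$ are multiplicative in orthogonal sums, and are unchanged by restriction of scalars.

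At a real place where $V$ has signature $(p,q)$ we use the Fock model; see \cite[Chapter VIII]{BW}. Choose an orthonormal basis $e_1,\dots,e_p$, $f_1,\dots,f_q$. It determines a maximal compact subgroup $K=\UU(p)\times\UU(q)$ and a Cartan complement $\fp$. The $K$-finite vectors are the polynomials in $z_1,\dots,z_p,w_1,\dots,w_q$. The space $\fp\otimes\BC$ has a basis $X_{ij},Y_{ij}$ acting by
$$X_{ij}=z_iw_j,\qquad Y_{ij}=-\frac{\partial^2}{\partial z_i\partial w_j},$$
where $X_{ij}+Y_{ij}\in\fp$ exchanges $e_i$ and $f_j$ and kills the other basis vectors. The group $K$ acts by a character $\kappa$ times linear substitutions, which preserve the span of the $z_i$ and that of the $w_j$. If $\zeta$ is the determinant of the substitution on the span of the $z_i$, then $\kappa/\zeta$ is an integral power of $\det$. Finally, for $p=q=1$ the vector $w_1$ is the extreme vector of a discrete series representation of weight $2$, so that
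\begin{equation}\label{coefficient}
\langle\exp t(X_{11}+Y_{11})\,w_1,w_1\rangle=\|w_1\|^2\cosh^{-2}t .
\end{equation}

\subsection{Periods over tori}\label{sec:tori}
Let $E/E_0$ be a quadratic extension of number fields with quadratic character $\eta$, and let $T$ be the $E_0$-torus of elements of norm one. We write $T_v$ for its points at a place $v$ of $E_0$, $T_\infty$ for the product of the archimedean $T_v$, and $[T]$ for the compact group $T(E_0)\bs T(\BA_{E_0})$. For finite $v$, let $U_v\subset T_v$ be the maximal compact subgroup. If $v$ does not split then $U_v=T_v$. If $v=\fp\bar\fp$ splits, then $T_v\simeq E_\fp^\times$ and $U_v\simeq\CO_\fp^\times$.

A character $\xi$ of $[T]$ gives the Hecke character $\tilde\xi(x)=\xi(x/\bar x)$ of $E$, which is trivial on the ideles of $E_0$. Let $\omega$ be a Weil representation of $T$, viewed as the unitary group of a hermitian line, and set
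$$P_\xi(\Phi)=\int_{[T]}\theta(\omega(t)\Phi)\xi(t)\,dt,\qquad Z_v(\Phi_v)=\int_{T_v}\langle\omega_v(t)\Phi_v,\Phi_v\rangle\xi_v(t)\,dt .$$

\begin{thm}\label{rallis}
There is a unitary Hecke character $\mu$ of $E$, depending only on $\omega$ and restricting to $\eta$ on the ideles of $E_0$, such that the following holds for every $\xi$.
\begin{enumerate}
\item For $\Phi=\otimes\Phi_v$, one has $P_\xi(\Phi)\ne0$ if and only if $L(\frac12,\mu\tilde\xi)\neq0$ and $Z_v(\Phi_v)\ne0$ for all $v$.
\item If $v$ splits then $Z_v$ is not identically zero. For almost all $v$ it is non-zero on the unramified vector.
\item If no $Z_v$ is identically zero, then $\mu\tilde\xi$ has root number $+1$.
\end{enumerate}
\end{thm}

This combines the Rallis inner product formula for the pair $(\UU(1),\UU(1))$ with the epsilon dichotomy. See \cite{Yang} and \cite{HKS}, and for arbitrary quadratic extensions \cite{Ichino} and \cite{Borade}.

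\section{Flats which bound}\label{sec:bound}
In this section we prove part (3) of Theorem \ref{main}. The groups in question are $\SL_n\BH$ with $n\geq3$, $\Sp(p,q)$ with $p,q\ge2$, $\SO^*(2n)$ with $n\ge5$, the complex groups not of type $A$, and the real exceptional groups of rank at least $2$.

A $G$-invariant $r$-form vanishes on a maximal flat, because the Weyl group contains an element which reverses the orientation of the flat. So it suffices to show that every class in $H^r(\Gamma;\BR)$ is represented by an invariant form, and for this we may assume that $\Gamma$ lies in the identity component of $G$.

By Vogan and Zuckerman \cite[Theorem 8.1 and Table 8.2]{VZ}, no non-trivial irreducible unitary representation of a group on our list has cohomology in degree at most $r$. If $\Gamma$ is cocompact, Matsushima's formula finishes the proof. Otherwise $\Gamma$ is arithmetic by the theorem of Margulis, and the $\BQ$-group defining it has no compact factor over $\BR$. Choose positive roots for $\mathfrak g\otimes\BC$ compatible with a minimal rational parabolic subgroup, and let $\rho$ be half their sum. Borel's theorem \cite[Theorem 4.4]{Borel}, see also \cite{Tshishiku2}, gives the desired conclusion provided that:
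\begin{itemize}
\item[(*)] For every Weyl group element $w$ of length at most $r$, the restriction of $w\rho$ to the maximal $\BQ$-split torus has positive coefficients with respect to the simple rational roots.
\end{itemize}

Recall that $\rho-w\rho$ is a sum of $\ell(w)$ distinct positive roots. Let $n$ now denote the rank of the irreducible root system underlying $G$. Write $\rho_i$ and $c_i$ for the coefficients of the simple root $\alpha_i$ in its half sum of positive roots and in its highest root. If $G$ is absolutely simple, it is enough that the coefficient of $\alpha_i$ in $\rho-w\rho$ be less than $\rho_i$. If $G$ is complex, then $r=n$, there are two copies of the root system, and it is enough that the two coefficients of $\alpha_i$ add up to less than $2\rho_i$. We use the tables in \cite{Bourbaki}.

For $\SL_m\BH$ we have $r=m-1$, $c_i=1$ and $\rho_i\ge m-\frac12$, so (*) holds.

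If the type is not $A$ and $n\ge3$, then $\rho_i/c_i>n/2$, except at the first node of $C_n$. At that node $\rho_1=n$, the highest root has coefficient $2$, and all other roots have coefficient at most $1$. This gives (*) for $\Sp(p,q)$ and $\SO^*(2n)$, where $r\le n/2$; at the exceptional node use $r+1<n$. It also gives (*) for the complex groups with $n\geq3$; at the exceptional node use $n+2<2n$.

In types $F_4,E_6,E_7,E_8$ we have $\rho_i/c_i>n\ge r$, except at one node in each of $F_4$ and $E_6$. There $\rho_i$ is $8$ and $11$ respectively, and again only the highest root has coefficient larger than $1$, namely $2$. Since $n+1<\rho_i$, condition (*) holds.

In type $G_2$ we have $\rho=5\alpha+3\beta$, and for $1\le\ell(w)\le2$ the difference $\rho-w\rho$ is one of $\alpha,\beta,4\alpha+\beta,\alpha+2\beta$. This settles the real and the complex group. In type $B_2$ we have $2\rho=3\alpha_1+4\alpha_2$ and the differences are $\alpha_1,\alpha_2,2\alpha_1+\alpha_2,\alpha_1+3\alpha_2$, which settles $\Sp_4\BC$.\qed

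\section{Central values}\label{sec:central}
In this section we prove Theorem \ref{nonvanishing}. We keep the notation of section \ref{sec:tori} and set $n=[E:\BQ]$. Let $\CU$ be the group of units of $E$ with $u\bar u=1$; it is generated by at most $n$ elements. Implied constants may depend on $E/E_0$ and $\lambda$.

\subsection{Prescribing characters}
The first lemma is a form of Chevalley's theorem on units \cite{Chevalley}.

\begin{lem}\label{extend}
For every $a\ge1$ there is $C$ such that for every $Y\ge C$ there is a set $\Sigma$ of at most $C$ split primes of $E_0$, with norms in $(Y,2Y]$, with the following property. Every character of $\prod_{v\notin\Sigma}U_v$ of order dividing $a$ extends to a finite order character of $[T]$ which is trivial on $T_\infty$ and at most tamely ramified at $\Sigma$.
\end{lem}
\begin{proof}
Let $b$ be $a$ times the number of roots of unity in $E$. If $u\in\CU$ equals $x^b$ with $x\in E$, then $x\bar x$ is a root of unity, and so $u\in\CU^a$. By the Grunwald--Wang theorem, an element of $E^\times$ which is a $2b$-th power modulo almost all primes is a $b$-th power.

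Take a representative $u$ of each of the finitely many classes of $\CU/\CU^{2b}$ outside $\CU^a$. It fails to be a $2b$-th power modulo infinitely many primes. This is a condition on Frobenius elements in a fixed extension. By Chebotarev's theorem, for large $Y$ it is satisfied by an unramified degree one prime of $E$ with norm in $(Y,2Y]$. Let $\Sigma$ consist of the primes of $E_0$ below these. They split, and an element of $\CU$ which is congruent to $1$ at all of them lies in $\CU^a$.

Extend the given character by $1$ on $T_\infty$ and on the principal units at $\Sigma$. We obtain a character of an open subgroup of $T(\BA_{E_0})$, and we have just seen that it kills the rational points of this subgroup. It therefore defines a character of a finite index subgroup of $[T]$, which we extend.
\end{proof}

\subsection{A modulus}
We need many split primes modulo which the units have small order simultaneously. The pigeonhole argument below is that of Prachar \cite{Prachar}; compare \cite{APR}. Let $\tilde E$ be the Galois closure of $E$ over $\BQ$, and fix $a_0$ such that $\tilde E$ contains no primitive $2^{a_0}$-th root of unity.

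\begin{lem}\label{modulus}
There is a sequence of finite sets $\CL$ of rational primes, with products $Q\to\infty$, and of integers $m$, such that:
\begin{enumerate}
\item every $\ell\in\CL$ splits completely in $E$, and $\ell\not\equiv1\pmod{2^{a_0}}$;
\item $\ell-1$ divides $m$ for every $\ell\in\CL$, and $\log m\le(\log Q)^{1/3+o(1)}$;
\item $\min\CL\to\infty$ and $\max\CL\le(\log Q)^{O(1)}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $L$ be the field obtained by adjoining the $2^{a_0}$-th roots of unity to $\tilde E$. Pick $\sigma\neq1$ in $\Gal(L/\tilde E)$; it is central in $\Gal(L/\BQ)$. Primes with Frobenius $\sigma$ satisfy (1). Let $\pi_\sigma(x;d)$ count those which are at most $x$ and congruent to $1$ modulo $d$. By Murty and Murty \cite{MM} there is $\vartheta>0$ with
$$\sum_d\Big|\pi_\sigma(x;d)-\frac{\pi(x)}{[L:\BQ]\varphi(d)}\Big|\ll\frac{x}{(\log x)^5},$$
where the sum is over the $d\le x^\vartheta$ prime to the discriminant of $L$.

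Take $y$ large and $x=(2y)^{3/\vartheta}$, and let $d$ range over the products of three distinct primes in $(y,2y]$. Then $\sum1/d\gg(\log y)^{-3}$, and hence $\sum\pi_\sigma(x;d)\gg x(\log y)^{-4}$. For each pair $(\ell,d)$ counted by this sum, the integer $u=(\ell-1)/d$ is at most $x/y^3$. So some value $u$ occurs for $\gg y^3(\log y)^{-4}$ pairs. Let $\CL$ be the set of the corresponding primes $\ell=du+1$, and let $m$ be $u$ times the product of all primes in $(y,2y]$. We have $\log m\ll y$, $\log Q\gg y^3(\log y)^{-4}$ and $y^3<\ell\le x$. The claims follow.
\end{proof}

From now on, asymptotic statements refer to this sequence. Choose a prime $\fp$ of $E$ above each $\ell\in\CL$, and let $\CP$ be the set of primes of $E_0$ below them. Define
$$\Cl=T(\BA_{E_0})\big/\,T(E_0)\,T_\infty\,\{u\in\textstyle\prod_vU_v\mid u_v\equiv1\text{ for }v\in\CP\}.$$
There is an exact sequence
$$\CU\to\prod_{\ell\in\CL}\mathbb F_\ell^\times\to\Cl\to\Cl_0\to1$$
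where $\Cl_0$ is a finite group independent of $Q$. Lemma \ref{modulus} has two consequences. The image of $\CU$ has at most $m^n$ elements. And the Sylow $2$-subgroup $H\subset\Cl$ has order $Q^{o(1)}$ and exponent dividing the fixed number $e=2^{a_0}|\Cl_0|$; here we use that $|\CL|=o(\log Q)$.

An ideal $\fc\subset\CO_E$ which is prime to $\CP$ has a class $[\fc]\in\Cl$, namely that of $x/\bar x$, where $x$ is an idele generating $\fc$ with component $1$ above $\CP$. Call $\fc$ {\em primitive} if it is prime to $\bar\fc$. A primitive ideal is divisible only by split primes, and is determined by $\fc/\bar\fc$.

\begin{lem}\label{count}
Each class in $\Cl$ contains $O(m^n(1+y^2/Q^2))$ primitive ideals of norm at most $y$.
\end{lem}
\begin{proof}
Fix integral representatives $\fd$ for the ideal classes of $E$; for large $Q$ they are prime to $\CP$. It suffices to count the $\fc$ for which $\fc\fd$ is principal, for one $\fd$. Write $\fc\fd=(\alpha)$, with all conjugates of $\alpha$ of size $O(y^{1/n})$. Given $[\fc]$, the residue of $\alpha/\bar\alpha$ in $\prod\mathbb F_\ell^\times$ lies in a given coset of the image of $\CU$. So it takes at most $m^n$ values.

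Cut the region of $E\otimes\BR$ containing the $\alpha$ into $O(1+y^2/Q^2)$ pieces of diameter at most $c\,(Q^2/y)^{1/n}$, with $c$ a small constant. Suppose that $\alpha$ and $\alpha'$ lie in the same piece and give the same residue. The integer
$$\delta=\alpha\bar\alpha'-\bar\alpha\alpha'=\alpha(\bar\alpha'-\bar\alpha)-\bar\alpha(\alpha'-\alpha)$$
has norm less than $Q^2$ in absolute value. It is divisible by every chosen $\fp$, and also by every $\bar\fp$ because $\bar\delta=-\delta$. Hence $\delta=0$. This gives $\fc/\bar\fc=\fc'/\bar\fc'$ and therefore $\fc=\fc'$.
\end{proof}

Let $\CB$ be the set of primitive ideals which are prime to $\CP$ and to the conductor of $\lambda$, and whose class lies in $H$. Write $\CB(y)$ for those of norm at most $y$. Then
\begin{equation}\label{Bcount}
|\CB(Q^{1/e})|\ll m^n,\qquad|\CB(y)|\le Q^{o(1)}(1+y^2/Q^2).
\end{equation}
The first bound follows from Lemma \ref{count} because $\fc\mapsto\fc^e$ injects $\CB$ into the primitive ideals of the trivial class. The second follows by summing over $H$.

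Set $Y=\exp((\log Q)^{2/5})$.

\begin{lem}\label{remove}
There is a set $\CR$ of split primes of $E_0$, disjoint from $\CP$ and prime to the conductor of $\lambda$, such that every ideal in $\CB(Y)$ other than $\CO_E$ is divisible by a prime above $\CR$. Each prime in $\CR$ has norm at most $Y$, and the product of their norms is $Q^{o(1)}$.
\end{lem}
\begin{proof}
Choose a maximal family $\fc_1,\dots,\fc_s$ of non-trivial ideals in $\CB(Y)$ for which the $\fc_i\bar\fc_i$ are pairwise coprime. Products of subfamilies are distinct and belong to $\CB$. Put $s_0=\lceil(\log Q)^{2/5}\rceil$. For large $Q$ we have $Y^{s_0}\le\exp(2(\log Q)^{4/5})\le Q^{1/e}$. If $s\ge s_0$ we would get $2^{s_0}\ll m^n$ from \eqref{Bcount}, contradicting Lemma \ref{modulus}(2). Thus $s<s_0$. Let $\CR$ be the set of primes below the prime factors of $\fc_1\cdots\fc_s$. The product of their norms is at most $Y^{s_0}$, and maximality of the family gives the divisibility.
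\end{proof}

\subsection{The average}
We can now prove Theorem \ref{nonvanishing}. Apply Lemma \ref{extend} with $a=2$ and the above $Y$. For large $Q$, the set $\Sigma$ is disjoint from $\CP\cup\CR$. We obtain a finite order character $\xi_1$ of $[T]$ which is trivial on $T_\infty$, has order exactly $2$ on $U_v$ for $v\in\CP\cup\CR$, is at most tame at $\Sigma$, and is trivial on all other $U_v$. Put $\lambda_1=\lambda\tilde\xi_1$ and let $\ff$ be its conductor. It is stable under conjugation, and is divisible by the primes above $\CP\cup\CR$ and by those ramified in $E/E_0$. With $D$ the absolute value of the discriminant of $E$, the number $X=(D\cdot N\ff)^{1/2}$ satisfies
$$Q\le X\le Q^{1+o(1)}.$$

Let $\xi$ range over the characters of $\Cl$ of odd order. Then $\xi_1\xi$ is still tamely and non-trivially ramified at $\CP$. So all the characters $\lambda_1\tilde\xi$ have conductor $\ff$, and they all have the gamma factor $\gamma(s)$ of $\lambda$.

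They also have root number $+1$. To see this, compute with an additive character $\psi$ of $E$ which is trivial on the adeles of $E_0$. A split place contributes a factor $\varepsilon(\frac12,\nu,\psi)\varepsilon(\frac12,\nu^{-1},\psi^{-1})=1$, and at the other places $\lambda_1\tilde\xi$ agrees with $\lambda$.

The inverse of $\lambda_1\tilde\xi$ is its Galois conjugate, and so has the same $L$-function, which is entire. The approximate functional equation \cite[Theorem 5.3]{IK} thus reads
$$L(\tfrac12,\lambda_1\tilde\xi)=2\sum_{(\fa,\ff)=1}\frac{\lambda_1(\fa)\xi([\fa])}{\sqrt{N\fa}}\,W\Big(\frac{N\fa}{X}\Big),$$
where
$$W(t)=\frac1{2\pi i}\int_{(2)}\frac{\gamma(\frac12+s)}{\gamma(\frac12)}\,t^{-s}\,\frac{ds}s$$
is bounded and decays rapidly. Every $\fa$ prime to $\ff$ is uniquely a product $\fb\fc$, with $\fb$ an ideal of $E_0$ and $\fc$ primitive. Moreover $[\fa]=[\fc]$ and $\lambda_1(\fb\CO_E)=\eta(\fb)$. Averaging over $\xi$ retains exactly the terms with $[\fc]\in H$. Hence the average of $\frac12L(\frac12,\lambda_1\tilde\xi)$ is
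\begin{equation}\label{average}
\sum_{\fc\in\CB,\ (\fc,\ff)=1}\frac{\lambda_1(\fc)}{\sqrt{N\fc}}\,I\Big(\frac{N\fc}X\Big),\qquad I(t)=\sum_{(\fb,\ff)=1}\frac{\eta(\fb)}{N\fb}\,W(t\,N\fb^2),
\end{equation}
where $N\fb$ is the norm of $\fb$ as an ideal of $E_0$.

The term $\fc=\CO_E$ is
$$I(1/X)=\frac1{2\pi i}\int_{(2)}L^{\ff}(1+2s,\eta)\,\frac{\gamma(\frac12+s)}{\gamma(\frac12)}\,X^s\,\frac{ds}s ,$$
where $L^\ff$ lacks the Euler factors at primes dividing $\ff$. There are $o(\log X)$ such primes. Moving the contour to $\operatorname{Re}s=-\frac14$ gives
$$I(1/X)=L^\ff(1,\eta)+O(X^{-1/4+o(1)}),\qquad L^\ff(1,\eta)\gg\frac1{\log X}.$$

By Lemma \ref{remove}, all other terms of \eqref{average} have $N\fc>Y$. For $t\ge1/X$ we have the trivial bound $I(t)\ll(1+t)^{-3}\log X$. By \eqref{Bcount}, the terms with $Y<N\fc\le Q^{1/e}$ contribute
$$O(m^nY^{-1/2}\log X)=O(Y^{-1/3}).$$
Summing over dyadic $y\ge Q^{1/e}$, the remaining terms contribute at most
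$$Q^{o(1)}\sum_y\frac{1+y^2/Q^2}{\sqrt y\,(1+y/X)^3}\le Q^{-1/(2e)+o(1)}.$$
Both contributions are $o(1/\log X)$. So the average is non-zero for large $Q$, and one of the characters $\chi=\tilde\xi_1\tilde\xi$ is as required. It is ramified at all of $\CP$, so letting $Q$ grow gives infinitely many.\qed

\section{Periodic maximal flats in unitary groups}\label{sec:unitary}
The following is the main result of this section.

\begin{prop}\label{unitary}
Let $k$ be totally real, $k'$ a totally imaginary quadratic extension of $k$, and $V$ a non-degenerate hermitian space over $k'$. If $\Gamma\subset\UU(V)(k)$ is a torsion free arithmetic subgroup, then every periodic maximal flat in $\Gamma\bs S$ is virtually essential.
\end{prop}

Let $(p_v,q_v)$ be the signature of $V$ at the real place $v$. After scaling the form we may assume that $p_v\le q_v$ for all $v$, so that $r=\sum p_v$. Write $k_\infty=k\otimes\BR$, and let $\tilde F$, $A$ and $\Lambda$ belong to the given flat.

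\subsection*{The torus}
Replacing $\Lambda$ by a finite index subgroup, we may assume that it lies in a maximal $k$-torus $\mathbf T\subset\UU(V)$. The group $\mathbf T(k_\infty)$ contains the projection of $\Lambda$ to $A$, and hence $A$ itself. Therefore $\mathbf T(k_\infty)=A\times C$ with $C$ compact. Since $\Lambda$ is cocompact in this group, $\mathbf T$ is anisotropic.

The centralizer of $\mathbf T$ in $\operatorname{End}_{k'}(V)$ is an \'etale algebra, stable under the adjoint involution, over which $V$ is free of rank one. As $\mathbf T$ is anisotropic, this algebra is a product of fields $E_j$, each stable under the involution. Let $E_{0,j}\subset E_j$ be the fixed field and $T_j$ the norm one torus of $E_j/E_{0,j}$. Then $\mathbf T$ is the product of the restrictions of scalars of the $T_j$, and $V$ is an orthogonal sum of hermitian lines over the $E_j$.

Fix a real place $v$ of $k$. The places of the $E_{0,j}$ above $v$ decompose $V_v$ orthogonally. A real place gives a definite line, on which the torus acts by scalars. A complex place gives a plane of signature $(1,1)$, on which the torus preserves the two isotropic lines. Because $\mathbf T(k_\infty)$ contains $A$, there are exactly $p_v$ planes, and so all the lines are negative. Choose an orthonormal basis of $V_v$ in which the $i$-th plane has isotropic vectors $e_i\pm f_i$, and the lines are spanned by the remaining $f_j$. These bases determine a point of $\tilde F$, with stabilizer $K\supset C$. In the notation of section \ref{sec:weil}, the Lie algebra of $A$ is spanned by the elements $H_i=X_{ii}+Y_{ii}$ at the various places.

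\subsection*{The form}
The compact group $\UU(1)(k_\infty)$ embeds in $[\UU(1)]$, so each of its characters extends to an automorphic one. We can thus choose a Weil representation $\omega$ of $\UU(V)$ with $\kappa=\zeta$ at every real place. At such a place, let $X_{ij}^*,Y^*_{ij}$ be the dual basis of $X_{ij},Y_{ij}$, and set
$$\beta_i=\sum_jw_j\,X_{ij}^*,\qquad\varphi_v=\beta_1\wedge\dots\wedge\beta_{p_v}.$$
This is the cocycle of \cite{BW} and \cite{Anderson}; for completeness we check the properties that we need.

The tensor $\sum z_iw_jX_{ij}^*=\sum z_i\beta_i$ is invariant when $K$ acts on polynomials by substitution. Hence the $\beta_i$ transform contragrediently to the $z_i$, and $\varphi_v$ transforms by $\zeta^{-1}$. As $\kappa=\zeta$, the form $\varphi_v$ is $K$-invariant. Its differential in relative Lie algebra cohomology is
$$\sum_iz_i\,\beta_i\wedge\varphi_v-\sum_{i,j}Y_{ij}^*\wedge\frac{\partial^2\varphi_v}{\partial z_i\partial w_j},$$
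and both sums vanish. Finally,
$$\varphi_v(H_1,\dots,H_{p_v})=w_1\cdots w_{p_v}.$$

Let $\varphi=\bigwedge_v\varphi_v$, and let $\Phi_\infty$ be the product of the monomials $w_1\cdots w_{p_v}$ over all $v$. For $\Phi_f\in\omega_f$, the function $g\mapsto\theta(\omega(g)\varphi\otimes\Phi_f)$ on $\UU(V)(k_\infty)$ defines a closed $r$-form $\Theta(\Phi_f)$ on $S$. It is invariant under a congruence subgroup. Identifying $\tilde F$ with $A$, its restriction to $\tilde F$ is
\begin{equation}\label{restriction}
\theta(\omega(a)\Phi_\infty\otimes\Phi_f)\,da .
\end{equation}
Since $C\subset K$ centralizes $A$ and $\varphi$ is $K$-invariant, $C$ fixes $\Phi_\infty$.

\subsection*{The period}
The restriction of $\omega$ to $\mathbf T$ is a tensor product of Weil representations of the $T_j$, and $\theta$ factors accordingly. Consider one factor $T=T_j$. The vector $\Phi_\infty$ is factorizable. Its component at an archimedean place of $E_{0,j}$ is the constant $1$ if the place is real, and a variable $w_i$ if it is complex. For the trivial character of $T_\infty$, the integrals $Z_v$ of these components are positive. This follows from the invariance under $C$ together with \eqref{coefficient}.

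At each finite non-split place $v$ the group $T_v$ is compact, so we can choose a character $\xi_{0,v}$ for which $Z_v$ is not identically zero. For almost all $v$ the unramified vector is fixed, and we choose the trivial character. The product of these characters has finite order. By Lemma \ref{extend} there is a character $\xi_0$ of $[T]$ which is trivial on $T_\infty$ and has these components at all finite non-split places.

By Theorem \ref{rallis}(2) and (3), the character $\lambda=\mu\tilde\xi_0$ has root number $+1$. Theorem \ref{nonvanishing} provides a character $\xi$ of $[T]$ which agrees with $\xi_0$ at all archimedean and all non-split places, and satisfies $L(\frac12,\mu\tilde\xi)\ne0$. By Theorem \ref{rallis}(1) and (2), $P_\xi$ is non-zero on some vector with the given archimedean component.

Taking the product over $j$, we obtain a character $\xi$ of $[\mathbf T]$, trivial on $\mathbf T(k_\infty)$, and a vector $\Phi_f$ with
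$$\int_{[\mathbf T]}\theta(\omega(t)(\Phi_\infty\otimes\Phi_f))\,\xi(t)\,dt\neq0 .$$
Let $U$ be a compact open subgroup of the finite adelic points of $\mathbf T$ which fixes $\Phi_f$ and is killed by $\xi$. The group $[\mathbf T]$ is a finite union of cosets of the image of $\mathbf T(k_\infty)U$, and $\xi$ is constant on each of them. So for some finite adelic point $t_0$ we have
$$\int_{(\mathbf T(k)\cap U)\bs\mathbf T(k_\infty)}\theta(\omega(t)\Phi_\infty\otimes\omega(t_0)\Phi_f)\,dt\ne0 .$$
Let $\Gamma'\subset\Gamma$ be a congruence subgroup fixing $\omega(t_0)\Phi_f$. By \eqref{restriction} and the invariance under $C$, the last integral is a non-zero multiple of the integral of $\Theta(\omega(t_0)\Phi_f)$ over $(\Lambda\cap\Gamma')\bs\tilde F$. This form is closed and descends to $\Gamma'\bs S$. Hence the flat is essential in $\Gamma'\bs S$, and Proposition \ref{unitary} is proved.\qed

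\section{Proof of Theorems \ref{list} and \ref{main}}\label{sec:proof}
All cases of Theorem \ref{list} reduce to Proposition \ref{unitary} in the same way.

\begin{lem}\label{equalrank}
Let $\mathbf H$ be a connected reductive $\BQ$-group with anisotropic center. Suppose that $\mathbf H$ embeds over $\BQ$ in a group $\Res_{k/\BQ}\UU(V)$ as in Proposition \ref{unitary}, and that the two groups have the same real rank. Then every periodic maximal flat in an arithmetic manifold defined by the derived group of $\mathbf H$ is virtually essential.
\end{lem}
\begin{proof}
Let $\Gamma$ be a neat arithmetic subgroup of the derived group, and let $\Lambda\subset\Gamma$ belong to the flat. Let $Z$ be a neat arithmetic subgroup of the center; it is cocompact in the real points of the center. Then $\Lambda\times Z$ centralizes a maximal $\BR$-split torus of $\mathbf H$ and projects isomorphically to a lattice in it. By assumption this torus is also maximal $\BR$-split in the unitary group. So $\Lambda\times Z$ belongs to a periodic maximal flat there. After passing to finite index subgroups, $\Gamma\times Z$ maps to a torsion free arithmetic subgroup of $\UU(V)(k)$. Now apply Proposition \ref{unitary} and Lemma \ref{transfer}.
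\end{proof}

\begin{proof}[Proof of Theorem \ref{list}]
In case (a), $M$ is defined by an absolutely simple group over a number field $k$. The field is totally real, since no factor of $S$ comes from a complex group. As type $D_4$ is excluded, the group is isogenous to the connected isometry group of a central simple $k$-algebra $\mathcal A$ with an involution $\sigma$ of the first kind \cite[Section 26]{KMRT}. Here we regard $A_1$ as $C_1$, $C_2$ as $B_2$, and $A_3$ as $D_3$. At each real place this isometry group is then $\SO(p,q)$, $\Sp_{2n}\BR$, or compact. The same description holds in case (b), with $\mathcal A$ a matrix algebra.

The algebra $\mathcal A$ has index at most $2$, so it is split by some totally imaginary quadratic extension $k'/k$. The tensor product of $\sigma$ with complex conjugation is an involution of the second kind on the matrix algebra $\mathcal A\otimes k'$, and hence is adjoint to a hermitian form. This embeds our group in some $\UU(V)$. At the real places the embedding is $\SO(p,q)\subset\UU(p,q)$, or $\Sp_{2n}\BR\subset\UU(n,n)$, or an inclusion of compact groups. The real ranks agree, so Lemma \ref{equalrank} applies.

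In cases (c) and (d), let $V$ be the given hermitian space, $n$ its dimension, and $\mathbf H=\Res_{k/\BQ}\UU(V)$. The center of $\mathbf H$ is anisotropic.

In case (c), let $k_0\subset k$ be a totally real field containing $d$. Scale the form so that $p_v\le q_v$ at every real place of $k$. Composing it with the trace turns $V$ into a hermitian space over $k_0(\sqrt{-d})/k_0$. A real place of $k$ contributes $(p_v,q_v)$ to the signatures of this space and $p_v$ to the real rank of $\mathbf H$. A complex place contributes $(n,n)$ to the signatures and a factor $\GL_n\BC$, of rank $n$, to $\mathbf H(\BR)$. So Lemma \ref{equalrank} applies again.

In case (d), the values of the hermitian form on the diagonal make $V$ a quadratic space over $k$, and $\UU(V)$ embeds in its special orthogonal group. At a split real place this is the inclusion $\GL_n\BR\subset\SO(n,n)$, and at the other real places both groups are compact. The real ranks agree, and we compose with the embedding from case (b).
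\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (3) was proved in section \ref{sec:bound}. Part (1) follows from the arithmeticity theorem of Margulis and case (a) of Theorem \ref{list}.

For part (2) we exhibit lattices covered by Theorem \ref{list}. For $\SO(p,q)$, take a quadratic form of signature $(p,q)$ over $\BQ$, or one over $\BQ(\sqrt2)$ which is definite at the second real place. For $\SU(p,q)$, take hermitian forms with the same signatures over the extensions of these two fields by $i$. For $\SL_n\BR$, take an isotropic hermitian form over $\BQ(\sqrt2)/\BQ$, or a form over $\BQ(\sqrt[4]2)/\BQ(\sqrt2)$ which is definite at the non-split real place. For $\SL_n\BC$, take a form over $k(i)/k$, either isotropic with $k=\BQ(\sqrt{-2})$, or definite at the real place with $k=\BQ(\sqrt[3]2)$. In each pair the first form is isotropic and gives a non-compact quotient, and the second is anisotropic and gives a compact one.
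\end{proof}

\section{Remarks}\label{sec:remarks}
The group $\GL_n$ does not satisfy the hypothesis of Lemma \ref{equalrank}, since its center is split. In this case one can integrate along the center. The resulting forms are Eisenstein classes of the kind studied by Bergeron, Charollois and Garc\'ia \cite{BCG}, and the non-vanishing we need is a theorem of Rohrlich.

\begin{prop}\label{sln}
Let $\CO$ be the ring of integers of an imaginary quadratic field $k'$, and let $\Gamma\subset\SL_n\CO$ be torsion free and of finite index. Then every periodic maximal flat in $\Gamma\bs\SL_n\BC/\SU_n$ is virtually essential.
\end{prop}
\begin{proof}
Consider the cone $\BR_+\times S$ of positive hermitian matrices $h$. For $x\in\BC^n$, the $n$-form
$$\varphi(x)=e^{-\pi x^*hx}\,(dh\,x)_1\wedge\dots\wedge(dh\,x)_n$$
is closed, and depends $\SL_n\BC$-equivariantly on $x$. Let $\Phi$ be a function on $k'^n$ which is supported on a lattice and periodic under a sublattice. The form $\Theta=\sum\Phi(x)\varphi(x)$ is invariant under a congruence subgroup $\Gamma'$. It decays rapidly at both ends of $\BR_+$: at one end because $\varphi(0)=0$, and at the other by Poisson summation, because $\int\varphi(x)\,dx=0$. Integrating along $\BR_+$ gives a closed $(n-1)$-form on $\Gamma'\bs S$.

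A periodic maximal flat identifies $k'^n$ with a field $E$ of degree $n$ over $k'$, and $\Lambda'=\Lambda\cap\Gamma'$ with a finite index subgroup of the units of relative norm one. In the coordinates given by the $k'$-embeddings of $E$ into $\BC$, the flat consists of diagonal matrices. Write $N$ for the norm from $E$ to $k'$. Integrating $(\det h)^s\,\Theta$ and unfolding shows that the period is a non-zero multiple of the value at $s=0$ of the continuation of
$$\sum_{x\in E^\times/\Lambda'}\Phi(x)\,\frac{N(x)}{|N(x)|}\,N_{E/\BQ}(x)^{-s-\frac12}.$$
There is a Hecke character $\lambda$ of $E$ with $\lambda((x))=N(x)/|N(x)|$ for all $x$ congruent to $1$ modulo some ideal. By \cite{Rohrlich89}, after a finite order twist we have $L(\frac12,\lambda)\neq0$. Splitting $L(s+\frac12,\lambda)$ according to ideal classes writes it as a finite combination of series of the above form. Hence some $\Phi$ gives a non-zero period.
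\end{proof}

Applying Lemma \ref{transfer} to $\SL_n\BZ\subset\SL_n\BZ[i]$ recovers the fact, due to Avramidi and Nguyen Phan, that the periodic maximal flats of $\SL_n\BZ$ are virtually essential.

Among lattices in simple groups of rank at least $2$, the ones we have not treated all lie in groups from part (2) of Theorem \ref{main}. They are those lattices of type $A_n$ which come from division algebras, or from hermitian forms not covered by Theorem \ref{list}, and those lattices of type $D_4$ which do not come from quadratic forms. We do not expect the answer in type $A_n$ to be independent of the lattice. Indeed, Clozel \cite{Clozel} showed that for certain lattices in $\SU(p,q)$ defined by division algebras, the low degree cohomology of all congruence subgroups consists of invariant forms.

In rank one, closed geodesics generate the first homology. Our results say when an individual flat is non-zero, and it is natural to ask how much the flats generate together. They cannot detect the invariant forms, so the best one can hope for is the following.

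\begin{quest}
Let $M$ be an irreducible locally symmetric manifold of rank $r$. Is every class in $H^r(M;\BR)$ which vanishes on all periodic maximal flats represented by an invariant form?
\end{quest}

This is a homological version of the higher rank Liv\v sic theorem, which Katok and Katok \cite{KK} proved for actions by toral automorphisms. By section \ref{sec:bound}, the answer is yes for the spaces in part (3) of Theorem \ref{main}.

\end{document}
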